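\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand\R{\mathbb R}
\newcommand\e{\varepsilon}
\newcommand\G{\Gamma}
\newcommand\Om{\Omega}
\newcommand\FF{\mathcal F_\e}
\newcommand\EE{\mathcal E}
\newcommand\dn{\partial_{\mathbf n}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Optimal rate for the generalized Cahn--Hilliard equation]
{The sharp interface limit of the generalized Cahn--Hilliard equation for all well-prepared data, with optimal rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Cahn--Hilliard equation with a mass supply and an external field in a smooth bounded domain of $\R^n$, $n\ge2$. We prove convergence to the classical solution of the forced Mullins--Sekerka problem, for as long as that solution exists. We assume only that the initial data converge in $L^1$, that their energies converge, and that the forcing terms converge in the natural energy spaces. The $L^1$ error is at most a constant times the sum of $\e$ and the error in the data. The order $\e$ is optimal, and convergence of the energies cannot be weakened to boundedness. The proof uses neither asymptotic expansions nor spectral estimates. It couples a relative energy inequality with an $L^1$ duality argument.
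\end{abstract}
\maketitle
\noindent\textbf{Keywords:} {\small Cahn--Hilliard equation, forcing, sharp interface limit, Mullins--Sekerka problem, relative energy, duality.}

\section{Introduction}

Antonopoulou, Karali and Orlandi \cite{AKO} proved the sharp interface limit of the generalized Cahn--Hilliard equation in the plane, for specially constructed initial data. In this paper we prove it for all well-prepared data in every dimension, and we determine the rate of convergence. To our knowledge the result is new even without forcing, so we review that case first.

\subsection{The Cahn--Hilliard equation}
Let $\Om\subset\R^n$, $n\ge2$, be a smooth bounded connected open set. Let $W$ be a double well potential with wells at $\pm1$, for instance $W(m)=\frac14(1-m^2)^2$, and let $f=W'$. The equation
\begin{equation}\label{ch}
\partial_t m=\Delta\big(-\e\Delta m+\e^{-1}f(m)\big),
\end{equation}
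with Neumann conditions, is the $H^{-1}$ gradient flow of
\[
\FF(m)=\int_\Om e(m)\,dx,\qquad e(m)=\frac\e2|\nabla m|^2+\frac1\e W(m).
\]
As $\e\to0$, this energy approximates $\sigma$ times the area of the interface between the phases $m\approx\pm1$, where $\sigma=\int_{-1}^1\sqrt{2W}$. Initial data are called \emph{well-prepared} for an interface $\G_0$ if they converge in $L^1$ to the function equal to $\pm1$ on the two sides of $\G_0$, and their energies converge to $\sigma|\G_0|$.

Pego \cite{Pego} found formally that the interface moves by the Mullins--Sekerka flow, which has smooth solutions for a short time \cite{CHY,ES}. Alikakos, Bates and Chen \cite{ABC} proved convergence to such solutions. They constructed approximate solutions of high order and used the spectral estimates of \cite{AF,Chen94}. Carlen, Carvalho and Orlandi \cite{CCO} gave another construction, by a Hilbert expansion. This approach gives error estimates, but the initial datum has to agree with an approximate solution up to a high power of $\e$.

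For more general data the known results are qualitative. Stoth \cite{Stoth} treated radial solutions. Chen \cite{Chen96} showed that solutions of bounded energy converge, along subsequences, to varifold solutions. Le \cite{Le08,Le10} proved convergence for well-prepared data when $n\le3$, under the additional hypothesis that the interface of the limit is smooth. For the limit problem itself, Fischer, Hensel, Laux and Simon \cite{FHLS} proved uniqueness and stability of classical solutions among the weak solutions of Hensel and Stinson \cite{HS}, again for $n\le3$. In \cite{Le10,FHLS} the dimension is restricted by the regularity theory for interfaces whose curvature is the trace of an $H^1$ function. For the Allen--Cahn equation, rates for general data were obtained by Fischer, Laux and Simon \cite{FLS}. We know of no such result for \eqref{ch}.

\subsection{The generalized Cahn--Hilliard equation}
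With a mass supply $G_1^\e$ and an external field $G_2^\e$, the equation becomes
\begin{equation}\label{gch}
\begin{aligned}
&\partial_t m^\e=\Delta\mu^\e+G_1^\e,\qquad
\mu^\e=-\e\Delta m^\e+\e^{-1}f(m^\e)-G_2^\e &&\text{in }\Om\times(0,T),\\
&\dn m^\e=\dn\mu^\e=0\ \text{ on }\partial\Om,\qquad m^\e(\cdot,0)=m_0^\e .
\end{aligned}
\end{equation}
Here $\mathbf n$ is the outer normal of $\partial\Om$. In general the mass is not conserved and the energy does not decrease. If $G_i^\e\to G_i$, the limit problem, derived formally in \cite{AKK}, is
\begin{equation}\label{ms}
\begin{aligned}
&-\Delta\mu=G_1\ \text{ in }\Om\setminus\G_t,\qquad \dn\mu=0\ \text{ on }\partial\Om,\\
&\mu=-\frac\sigma2K-G_2,\qquad V=-\frac12[\partial_\nu\mu]\quad\text{ on }\G_t .
\end{aligned}
\end{equation}
Our sign conventions for the curvature $K$ and the velocity $V$ are fixed in Section \ref{s2}.

In \cite[Theorems 2.5 and 2.7]{AKO} it is assumed that $n=2$, that the $G_i^\e$ are smooth and have expansions in powers of $\e$, and that \eqref{ms} has a unique classical solution. Approximate solutions $m^{(N)}$ are constructed, and it is shown that
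\[
\|m^\e-m^{(N)}\|_{L^3(\Om\times(0,T))}\le\e^\lambda\qquad\text{if}\quad m_0^\e=m^{(N)}(\cdot,0),
\]
for $\lambda>13/3$ and $N$ large. Later work on small random forcing, such as \cite{ABK,BM}, also starts from an approximate solution.

Our main result, Theorem \ref{main}, removes this restriction on the data. If $\chi=\pm1$ denotes the phases of the classical solution, it gives
\[
\sup_{t\le T}\|m^\e(t)-\chi(t)\|_{L^1(\Om)}\le C(\e+\delta_\e)
\]
in every dimension, where $\delta_\e$ is the error in the data. Theorem \ref{sharp} shows that the order $\e$ is exact and that well-preparedness cannot be dropped.

The proof has two parts. In Section \ref{s3} we show that a variant of the relative energy of \cite{FLS} obeys a Gronwall inequality, up to the term $\|m^\e-\chi\|_{L^1}$. This term is linear in the displacement of the interface, while the functionals of \cite{FLS,FHLS} are quadratic in it. In Section \ref{s4} we therefore estimate it directly, by testing the equation with the harmonic extension of a backward solution of the linearized flow.

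This $L^1$ duality method was used by Otto, Scholtes and Westdickenberg \cite{OScW} for \eqref{ch} on the line. The version with harmonic extensions is due to Otto, Schubert and Westdickenberg \cite{OSW}, who studied relaxation to a plane in the Mullins--Sekerka flow for $n\le3$. Here we carry it out for a diffuse interface near a curved moving one. We treat the excess energy and the $L^1$ distance as quantities of the same order, and we show that the nonlinear errors then have an integrable singularity in time. No regularity of the diffuse interface is needed, which is why the dimension plays no role. Section \ref{s5} combines the two estimates, and the Appendix contains two linear estimates.

\section{Notations and main results}\label{s2}

\subsection{Interfaces and solutions}
Integrals without a domain are taken over $\Om$. We write $\|\cdot\|_p$ for the $L^p$ norm, $H^{-1}$ for the dual of $H^1=H^1(\Om)$, and $\langle\cdot,\cdot\rangle$ for the pairing between them.

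Let $\G_t\subset\Om$, $t\in[0,T]$, be a smooth family of nonempty compact embedded hypersurfaces without boundary, not necessarily connected. We assume that $\Om\setminus\G_t$ is the disjoint union of two open sets $\Om_t^\pm$, one on each side of $\G_t$. Set
\[
\chi=\pm1\ \text{ in }\Om^\pm_t,\qquad d(x,t)=\chi(x,t)\dist(x,\G_t).
\]
Fix $\rho_0\in(0,1)$ such that, for all $t$, the set $\{|d|\le2\rho_0\}$ lies in $\Om$ and $d$ is smooth on it. In the tube $U_t=\{|d|<\rho_0\}$ we put
\[
\nu=\nabla d,\qquad V=-\partial_td,\qquad \nabla'=\nabla-\nu\,\partial_\nu .
\]
On $\G_t$ we put $K=\Delta d$, and $[\,\cdot\,]$ is the trace from $\Om_t^+$ minus the trace from $\Om_t^-$. Functions on $\G_t$ are extended to $U_t$ as constants along normals.

We use the weight $\omega=\min\{|d|/\rho_0,1\}$ and a cut-off $\zeta=\zeta(d)$. Here $\zeta\in C_c^\infty(-\rho_0,\rho_0)$, $0\le\zeta\le1$, and $\zeta=1$ on $[-\rho_0/2,\rho_0/2]$. For an $H^1$ vector field $X$ with compact support in $\Om$,
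\begin{equation}\label{gauss}
\int\chi\dv X=-2\int_{\G_t}X\cdot\nu .
\end{equation}

\medskip\noindent\textbf{A1: Assumptions on $W$.} $W\in C^2(\R)$, $W(\pm1)=0$, and $W(m)\ge c(|m|-1)^2$ for some $c>0$. Moreover $W''\ge-C$ and $|W'|\le C(1+W)$.

\medskip\noindent\textbf{A2: Assumptions on the limit problem.} $G_1,G_2\in C^\infty(\overline\Om\times[0,T])$, and $(\G_t,\mu)$ is a classical solution of \eqref{ms} on $[0,T]$. This means that $\G_t$ is as above, and that $\mu$ is continuous and is smooth up to the boundary in each of the two space-time phases.

\begin{defin}\label{sol}
Let $\FF(m_0^\e)<\infty$, $G_1^\e\in L^2(0,T;H^{-1})$ and $G_2^\e\in L^2(0,T;H^1)$. A solution of \eqref{gch} is a pair
\[
m^\e\in C([0,T];L^2)\cap L^2(0,T;H^2)\cap H^1(0,T;H^{-1}),\qquad \mu^\e\in L^2(0,T;H^1),
\]
with $m^\e(0)=m_0^\e$ and $\dn m^\e=0$, such that the formula for $\mu^\e$ in \eqref{gch} holds a.e.,
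\[
\langle\partial_tm^\e,\phi\rangle+\int\nabla\mu^\e\cdot\nabla\phi=\langle G_1^\e,\phi\rangle\qquad\text{for }\phi\in H^1\text{ and a.e. }t,
\]
and $\FF(m^\e(t))$ is absolutely continuous with derivative $\langle\partial_tm^\e,\mu^\e+G_2^\e\rangle$.
\end{defin}

For fixed $\e$, existence and uniqueness follow from the usual approximation and monotonicity arguments, cf.\ \cite{EZ}. The last two inequalities in A1 serve only this purpose. Our estimates use only the properties listed in the definition.

\medskip\noindent\textbf{Notational convention.} The constants $c,C>0$ depend only on $\Om$, $W$, $T$ and the objects in A2. Further dependence is shown by a subscript.

\subsection{Main results}
The error in the data is measured by
\begin{equation}\label{delta}
\begin{split}
\delta_\e={}&\|m_0^\e-\chi(0)\|_1+\big(\FF(m_0^\e)-\sigma|\G_0|\big)_+\\
&+\|G_1^\e-G_1\|_{L^2(0,T;H^{-1})}+\|G_2^\e-G_2\|_{L^2(0,T;H^1)} .
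\end{split}
\end{equation}

\begin{thm}\label{main}
Let $n\ge2$ and assume A1 and A2. There are $\eta_0>0$ and $C$ such that every solution of \eqref{gch} with $\e+\delta_\e\le\eta_0$ satisfies, for all $t\in[0,T]$,
\begin{equation}\label{est1}
\|m^\e(t)-\chi(t)\|_1+\big|\FF(m^\e(t))-\sigma|\G_t|\big|+\int\dist(x,\G_t)\,e(m^\e(t))\le C(\e+\delta_\e).
\end{equation}
Moreover,
\begin{equation}\label{est2}
\int_0^T\|\mu^\e-\mu\|_{H^1}^2\,dt\le C(\e+\delta_\e).
\end{equation}
\end{thm}

\begin{cor}\label{cor}
If the initial data are well-prepared and $G_i^\e\to G_i$ in the norms of \eqref{delta}, then $m^\e\to\chi$ in $C([0,T];L^1)$, $\mu^\e\to\mu$ in $L^2(0,T;H^1)$, and $\FF(m^\e(t))\to\sigma|\G_t|$ uniformly in $t$. Furthermore, \eqref{ms} has at most one classical solution with given initial phases.
\end{cor}

\begin{rem}\label{data}
Let $\bar m$ solve $\bar m'=\sqrt{2W(\bar m)}$, $\bar m(0)=0$. By A1 it converges exponentially to $\pm1$. Hence the datum
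\begin{equation}\label{glued}
m_0^\e=\zeta\,\bar m(d/\e)+(1-\zeta)\chi\qquad(t=0)
\end{equation}
satisfies $\|m_0^\e-\chi(0)\|_1+|\FF(m_0^\e)-\sigma|\G_0||\le C\e$. The same holds for the data of \cite{AKO}. Their forcing terms contribute $O(\e)$ to $\delta_\e$, provided the remainder in the expansion of $G_2^\e$ is $O(\e)$ in $H^1$.

For the quartic potential and $1\le p\le4$ we have $|m-\chi|^p\le C(|m-\chi|+W(m))$. So \eqref{est1} also gives $\|m^\e(t)-\chi(t)\|_p^p\le C(\e+\delta_\e)$.
\end{rem}

\begin{thm}\label{sharp}
{\rm(a)} Assume A1, A2 and $\delta_\e\le M\e$. Then, for small $\e$,
\[
\inf_{t\le T}\|m^\e(t)-\chi(t)\|_1\ge c\e .
\]
If $V$ does not vanish identically, then also $\int_0^T\|\nabla(\mu^\e-\mu)\|_2^2\,dt\ge c\e$.

{\rm(b)} Let $\Om$ be the unit ball, let all forcing terms vanish, and let $\chi$ be the stationary solution with $\Om^-_t=\{|x|<1/2\}$. There are $T,c>0$, a sequence $\e_j\to0$ and initial data of bounded energy with $m_0^{\e_j}\to\chi$ in $L^1$, such that
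\[
\liminf_{j\to\infty}\|m^{\e_j}(t)-\chi\|_1\ge ct\qquad\text{for }t\in[0,T].
\]
\end{thm}

\begin{rem}
As in \cite{ABC,AKO}, we assume that the classical solution exists and stays away from $\partial\Om$. We do not obtain the higher order corrections of \cite{CCO,AKO}, which are not determined by the limit of the data. The example in Theorem \ref{sharp}(b) has excess energy $\sigma|\partial\Om|$. We do not know whether convergence persists when the excess is small but independent of $\e$.
\end{rem}

\section{The relative energy estimate}\label{s3}

In this section and the next we write $m=m^\e$ and $\eta=\e+\delta_\e$, and we assume $\eta\le1$. Put
\[
v^\e=\mu^\e+G_2^\e=-\e\Delta m+\e^{-1}f(m),\qquad v=\mu+G_2,\qquad w=v^\e-v,\qquad R=m-\chi .
\]
The function $v$ is Lipschitz in $(x,t)$ and equals $-\sigma K/2$ on $\G_t$. We have $\langle\partial_t\chi,\phi\rangle=-2\int_{\G_t}V\phi$. Subtracting the weak form of \eqref{ms} from that of \eqref{gch} therefore gives
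\begin{equation}\label{diff}
\langle\partial_tR,\phi\rangle+\int\nabla w\cdot\nabla\phi=\langle G,\phi\rangle
:=\langle G_1^\e-G_1,\phi\rangle+\int\nabla(G_2^\e-G_2)\cdot\nabla\phi ,
\end{equation}
and $\|G\|_{L^2(0,T;H^{-1})}\le\delta_\e$.

Define $\psi$ by $\psi(-1)=-\sigma/2$, with $\psi'=\sqrt{2W}$ on $[-1,1]$ and $\psi'=0$ elsewhere. Then $\Psi=2\psi/\sigma$ is Lipschitz, $|\Psi|\le1$ and $\Psi(\pm1)=\pm1$. We split
\[
R=Z+k(m),\qquad Z=\Psi(m)-\chi,\qquad k(m)=m-\Psi(m).
\]
Since $k$ is Lipschitz and $k(\pm1)=0$, A1 gives $|k|\le C\sqrt W$.

Let $\xi=(1-\omega)\nu$ in $U_t$ and $\xi=0$ elsewhere. This field is Lipschitz. We set
\begin{gather*}
\EE(t)=\int\big(e(m)-\xi\cdot\nabla\psi(m)\big),\qquad L(t)=\|Z\|_1,\\
N(t)=\EE(t)+L(t)+\e,\qquad D(t)=\int_0^t\|\nabla w\|_2^2\,ds .
\end{gather*}
The functional $\EE$ is that of \cite{FLS}, except that $|\xi|$ decreases linearly, instead of quadratically, away from $\G_t$.

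\begin{thm}\label{energy}
There are $N_0\in(0,1]$ and $C_1$ such that, if $N\le N_0$ on $[0,t]$, then
\[
N(t)+D(t)\le C_1L(t)+C\eta+C\int_0^tN(s)\,ds .
\]
\end{thm}

\subsection{Coercivity}
By \eqref{gauss}, every Lipschitz function $a$ satisfies
\begin{equation}\label{calib}
\int a\,\xi\cdot\nabla\psi(m)=\sigma\int_{\G_t}a-\frac\sigma2\int Z\dv(a\xi).
\end{equation}
Taking $a=1$ we get
\begin{equation}\label{gap}
\EE=\FF(m)-\sigma|\G_t|+\frac\sigma2\int Z\dv\xi .
\end{equation}
In particular $N$ is continuous in time. Also $L(0)\le C\|R(0)\|_1$, so that
\begin{equation}\label{init}
N(0)\le C\eta .
\end{equation}

\begin{lem}\label{coer}
We have $\EE\ge0$. If $N\le1$, then $\FF(m)\le C$ and
\begin{gather}
\int\omega\,e(m)+\int_{\{|m|\ge1\}}\frac{W(m)}\e\le C\EE,\label{c1}\\
\int_{U_t}\Big(\e|\nabla'm|^2+\frac1\e\big(\e\partial_\nu m-\psi'(m)\big)^2+\big(\partial_\nu\Psi(m)\big)_-\Big)\le C\EE,\label{c2}\\
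\int_{U_t}|\nabla'\Psi(m)|\le C\EE^{1/2},\qquad \int_{U_t}|d|^{1/2}|\nabla'\Psi(m)|\le C\EE,\label{c3}\\
\int\sqrt{W(m)}\le C\big(\e+\sqrt{\e\EE}\big),\qquad \|R\|_1+\|R\|_2^2\le CN.\label{c4}
\end{gather}
\end{lem}

\begin{proof}
The bound on $\FF$ follows from \eqref{gap}. The integrand of $\EE$ equals
\[
\frac1{2\e}\big|\e\nabla m-\psi'(m)\xi\big|^2+\frac1\e\Big(W(m)-\frac12\psi'(m)^2|\xi|^2\Big).
\]
The second term is at least $\omega W(m)/\e$, and it equals $W(m)/\e$ where $|m|\ge1$. This gives $\EE\ge0$ and \eqref{c1}. It also bounds the first two terms of \eqref{c2}, since $\xi=(1-\omega)\nu$. Where $\partial_\nu m<0$, the integrand of $\EE$ is at least $e(m)\ge|\nabla\psi(m)|$, which bounds the third term.

Next, $|\nabla'\Psi(m)|\le C(W(m)/\e)^{1/2}(\e|\nabla'm|^2)^{1/2}$. So \eqref{c3} follows from the Cauchy--Schwarz inequality, \eqref{c1} and \eqref{c2}.

On the set where $|m|\ge1$ or $\omega\ge1/2$, the integral of $\sqrt{W(m)}$ is at most $C\sqrt{\e\EE}$, by \eqref{c1}. On the complement $\sqrt{W(m)}\le C\psi'(m)|\xi|^2$, and
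\[
\int\psi'(m)|\xi|^2=-\e\int m\dv\xi-\int\xi\cdot\big(\e\nabla m-\psi'(m)\xi\big)\le C\e+C\sqrt{\e\EE}.
\]
The last bound in \eqref{c4} follows from $|R|\le|Z|+C\sqrt{W(m)}$, $|Z|\le2$ and $\int W(m)\le C\e$.
\end{proof}

\subsection{The Gibbs--Thomson relation}
The next lemma computes the trace of $w$ on the sharp interface. It is a quantitative form of the first variation argument in \cite{LM,Chen96}. What matters later is that the term containing $\nabla w$ involves no derivative of $\gamma$.

\begin{lem}\label{gt}
There is $N_0\in(0,1]$ such that, for a.e.\ $t$ with $N(t)\le N_0$ and all $\gamma\in C^2(\G_t)$,
\begin{gather}
\Big|2\int_{\G_t}\gamma w-\frac\sigma2\int\zeta\nabla\gamma\cdot\nabla\Psi(m)\Big|
\le C\|\gamma\|_{C^1}N+C\|\gamma\|_\infty N^{1/2}\|\nabla w\|_2,\label{gt1}\\
\Big|\int\zeta\nabla\gamma\cdot\nabla\Psi(m)\Big|\le C\|\gamma\|_{C^2}L,\qquad
\|w\|_{H^1}\le C\big(\|\nabla w\|_2+N\big).\label{gt2}
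\end{gather}
\end{lem}

\begin{proof}
Let $X=\zeta\gamma\nu$ and $a=\dv X$. Since $\nabla\gamma\cdot\nu=0$, we have $a=\gamma(\zeta'+\zeta\Delta d)$. The tensor $S=e(m)I-\e\nabla m\otimes\nabla m$ belongs to $W^{1,1}$, because $m\in H^2$ and $f(m)\in L^2$. It satisfies $\dv S=v^\e\nabla m$. Hence, by \eqref{gauss},
\[
-\int\nabla X:S=-\int m\dv(v^\e X)=-\int R\dv(v^\e X)+2\int_{\G_t}\gamma v^\e .
\]
As $2v=-\sigma K$ on $\G_t$, this reads
\begin{equation}\label{gtid}
2\int_{\G_t}\gamma w=\int R\dv(v^\e X)-\int\nabla X:S+\sigma\int_{\G_t}K\gamma .
\end{equation}
Writing $v^\e=v+w$ and using \eqref{c4}, we bound the first term on the right by $C\|\gamma\|_\infty(N+N^{1/2}\|w\|_{H^1})$. Since $\nabla^2d\,\nu=0$,
\[
\nabla X:S=a\,e(m)-\e\gamma\big(\zeta'(\partial_\nu m)^2+\zeta\,\nabla^2d\,\nabla'm\cdot\nabla'm\big)-\e\zeta\,\partial_\nu m\,\nabla\gamma\cdot\nabla'm .
\]
We integrate the three terms in turn.

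In the first, replacing $e(m)$ by $\xi\cdot\nabla\psi(m)$ costs at most $C\|\gamma\|_\infty\EE$. We have $|\dv(a\xi)|\le C\|\gamma\|_\infty$ and $a=K\gamma$ on $\G_t$. So \eqref{calib} gives $\int a\,e(m)=\sigma\int_{\G_t}K\gamma+O(\|\gamma\|_\infty N)$.

The second term contributes $O(\|\gamma\|_\infty\EE)$ by \eqref{c1} and \eqref{c2}, because $\omega\ge1/2$ on the support of $\zeta'$.

In the third, replacing $\e\partial_\nu m$ by $\psi'(m)$ costs at most $C\|\gamma\|_{C^1}\EE$, by \eqref{c2}.

Inserting these in \eqref{gtid}, we obtain \eqref{gt1} with $\|w\|_{H^1}$ in place of $\|\nabla w\|_2$. Take $\gamma=1$ in this inequality. By the Poincar\'e and trace inequalities,
\[
\|w\|_{H^1}\le C\|\nabla w\|_2+C\Big|\int_{\G_t}w\Big|\le C\|\nabla w\|_2+CN+CN^{1/2}\|w\|_{H^1}.
\]
For $N_0$ small, this proves the second bound in \eqref{gt2}, and \eqref{gt1} follows. Finally, $\zeta\nabla\gamma$ is tangent to $\G_t$, so $\int\zeta\nabla\gamma\cdot\nabla\Psi(m)=-\int Z\dv(\zeta\nabla\gamma)$ by \eqref{gauss}. This proves the first bound in \eqref{gt2}.
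\end{proof}

\subsection{Proof of Theorem \ref{energy}}
Let $H=\FF(m)-\sigma|\G_t|-\int Rv$. We have
\[
\frac{d}{dt}\FF(m)=\langle\partial_tR+\partial_t\chi,w+v\rangle,\qquad
\frac d{dt}\sigma|\G_t|=\sigma\int_{\G_t}KV=\langle\partial_t\chi,v\rangle .
\]
Together with \eqref{diff} for $\phi=w$, this gives
\[
H'=-\|\nabla w\|_2^2+\langle G,w\rangle-2\int_{\G_t}Vw-\int R\,\partial_tv .
\]
By Lemma \ref{gt} with $\gamma=V$, \eqref{c4} and Young's inequality,
\[
H'+\tfrac12\|\nabla w\|_2^2\le CN+C\|G\|_{H^{-1}}^2 .
\]
We integrate in time and use $H(0)\le C\eta$ and $\delta_\e^2\le\eta$. It remains to note that, by \eqref{gap} and \eqref{c4},
\[
\EE\le H+CL+C\big(\e+\sqrt{\e\EE}\big)\le H+C(L+\e)+\tfrac12\EE .\qquad\qed
\]

\section{The $L^1$ estimate}\label{s4}

\begin{thm}\label{l1}
For every $\kappa>0$ there is $C_\kappa$ such that, if $N\le N_0$ on $[0,t]$, then
\[
L(t)\le\kappa\big(N(t)+D(t)\big)+C_\kappa\Big(\eta+N(t)^{\frac n{n-1}}+\int_0^t(t-s)^{-5/6}N(s)\,ds\Big).
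\]
\end{thm}

The time $t$ is fixed throughout this section, and $s\in[0,t]$ is the running time. We construct a test function $\Phi$, estimate the evolution of $\int\Phi R$, and then show that $\int\Phi R$ recovers $L$ at $s=t$. All constants are independent of $t$.

\subsection{Construction of the test function}
Let $\Sigma=\G_t$, with area element $dS$ and Laplace--Beltrami operator $\Delta_\Sigma$, and let $A=\sqrt{-\Delta_\Sigma}$. Let $\mathsf x_s:\Sigma\to\G_s$ be the flow of the velocity $V\nu$, with $\mathsf x_t$ the identity. On $U_s$ we use the coordinates $(y,r)\in\Sigma\times(-\rho_0,\rho_0)$ defined by
\[
x=\mathsf x_s(y)+r\,\nu(\mathsf x_s(y),s).
\]
Then $r=d$, $\partial_r=\partial_\nu$, and $|\nabla'u|$ is comparable to $|\nabla_yu|$. Moreover
\[
dx=J\,dr\,dS,\qquad \Delta=\partial_r^2+(\Delta d)\partial_r+\Delta_{r,s},
\]
where $\Delta_{r,s}=\dv\nabla'$ is the Laplace--Beltrami operator of the level set $\{d(\cdot,s)=r\}$. At $(r,s)=(0,t)$ we have $J=1$ and $\Delta_{r,s}=\Delta_\Sigma$. Therefore
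\begin{equation}\label{frozen}
|J-1|\le C(|r|+t-s),\qquad \Delta_{r,s}-\Delta_\Sigma=rP_1+(t-s)P_2 .
\end{equation}
Here $P_1,P_2$ are second order operators in $y$ whose coefficients are bounded together with their derivatives in $(y,r,s)$.

Given a measurable function $\varphi$ on $\Sigma$ with $|\varphi|\le1$, set
\[
\ell=\big(\e^{3/2}+t-s\big)^{1/3},\qquad
p(\cdot,r,s)=\exp\Big(-|r|A-\frac\sigma2\ell^3A^3\Big)\varphi,\qquad q=-Ap .
\]
Note that $\ell\le C$ and $t-s\le C\ell$. The functions $p$ and $q$ are continuous, and they are smooth in $\{r\ge0\}$ and in $\{r\le0\}$. For $r\ne0$,
\begin{equation}\label{peq}
\partial_sp=\frac\sigma2\Delta_\Sigma q,\qquad \partial_rp=\sgn(r)\,q,\qquad \partial_r^2p+\Delta_\Sigma p=0 .
\end{equation}
A derivative in $r$ acts on $p$ as $\pm A$, and a derivative in $s$ as $\frac\sigma2A^3$. So Lemma \ref{mult} of the Appendix gives
\begin{equation}\label{pb}
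|\nabla_{y,r}^j\partial_s^ip|\le C_{i,j}(\ell+|r|)^{-j-3i},\qquad |\nabla_{y,r}^jq|\le C_j(\ell+|r|)^{-j-1}.
\end{equation}
We write $q_0=q|_{r=0}$ and regard all these functions as functions on $U_s$.

Let $\Phi(\cdot,s)$ be harmonic in $\Om\setminus\G_s$, with $\Phi=p|_{r=0}$ on $\G_s$ and $\dn\Phi=0$ on $\partial\Om$. Every component of $\Om\setminus\G_s$ borders on $\G_s$, so $\Phi$ exists and is unique. It is smooth up to the boundary in each space-time phase, and hence Lipschitz in $(x,s)$.

\begin{lem}\label{test}
With $\partial_s\Phi$ taken at fixed $x$, we have
\begin{gather}
|\Phi|\le C,\qquad|\nabla\Phi|\le C\ell^{-1},\qquad|\Phi-\zeta p|\le C\omega^{1/2},\label{t1}\\
\Big|\partial_s\Phi-\frac\sigma2\zeta\Delta_\Sigma q\Big|\le C\ell^{-5/2},\label{t2}\\
\frac12[\partial_\nu\Phi]=q_0+\gamma_1,\qquad\|\gamma_1\|_\infty\le C\ell^{-1},\qquad\|\gamma_1\|_{C^2}\le C\ell^{-5/2}.\label{t3}
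\end{gather}
\end{lem}

\begin{proof}
The function $\Phi_1=\Phi-\zeta p$ vanishes on $\G_s$ and satisfies the Neumann condition on $\partial\Om$. By \eqref{peq}, away from $\G_s$ it solves
\[
-\Delta\Phi_1=B:=\zeta(\Delta_{r,s}-\Delta_\Sigma)p+(2\zeta'+\zeta\Delta d)\partial_rp+(\zeta''+\zeta'\Delta d)p .
\]
The derivative in $s$ at fixed $x$ differs from that at fixed $(y,r)$ by a smooth vector field in $(y,r)$. So \eqref{frozen} and \eqref{pb} give
\[
|\nabla^jB|\le C(\ell+|r|)^{-1-j}\quad(j=0,1,2),\qquad|\partial_sB|\le C(\ell+|r|)^{-4}\le C\ell^{-5/2}\omega^{-3/2}.
\]
In particular $|B|\le C\omega^{-3/2}$, and Lemma \ref{barrier} yields $|\Phi_1|\le C\omega^{1/2}$.

By interpolation, $\|B\|_{C^{1,1/2}}\le C\ell^{-5/2}$ on each side of $\G_s$. The Schauder estimates \cite[Chapter 6]{GT} and interpolation then give, on each side,
\[
\|\Phi_1\|_{C^{3,1/2}}\le C\ell^{-5/2},\qquad\|\nabla\Phi_1\|_\infty\le C\ell^{-5/7}\le C\ell^{-1}.
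\]
This proves \eqref{t1}, and also \eqref{t3} with $\gamma_1=\frac12[\partial_\nu\Phi_1]$.

The function $\partial_s\Phi_1$ has Laplacian $-\partial_sB$ and satisfies the Neumann condition. Its one-sided traces on $\G_s$ are $-V\partial_\nu\Phi_1=O(\ell^{-1})$. Lemma \ref{barrier} gives $|\partial_s\Phi_1|\le C\ell^{-5/2}$. Finally, $\partial_s(\zeta p)=\frac\sigma2\zeta\Delta_\Sigma q+O(\ell^{-1})$ by \eqref{peq} and \eqref{pb}. This proves \eqref{t2}.
\end{proof}

\subsection{Evolution of the tested error}

\begin{lem}\label{evol}
For a.e.\ $s\in(0,t)$ with $N(s)\le N_0$,
\begin{equation}\label{ev}
\Big|\frac d{ds}\int\Phi R\Big|\le C\ell^{-5/2}N+C\ell^{-1}\big(N^{1/2}\|\nabla w\|_2+\|G\|_{H^{-1}}\big).
\end{equation}
\end{lem}

\begin{proof}
Let $\gamma=q_0+\gamma_1$. By \eqref{diff} and Green's formula,
\[
\frac d{ds}\int\Phi R=\int R\,\partial_s\Phi+2\int_{\G_s}\gamma w+\langle G,\Phi\rangle .
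\]
By \eqref{pb} and \eqref{t3}, $\|\gamma\|_\infty\le C\ell^{-1}$ and $\|\gamma\|_{C^1}\le C\ell^{-5/2}$. We apply \eqref{t2} and \eqref{c4} to the first term on the right, and \eqref{t1} to the third. To the second we apply \eqref{gt1}, and then \eqref{gt2} with $\gamma_1$. Up to terms bounded by the right side of \eqref{ev}, the derivative then equals $\frac\sigma2(I_1+I_2)$, where
\[
I_1=\int\zeta(\Delta_\Sigma q)Z+\int\zeta\nabla q_0\cdot\nabla\Psi(m),\qquad I_2=\int\zeta(\Delta_\Sigma q)\,k(m).
\]
The direct bound $C\ell^{-3}N$ for these terms is not integrable in time, uniformly in $\e$. We gain half a power of $\ell$ in each of them.

\smallskip\noindent\emph{Estimate of $I_1$.}
By \eqref{frozen} and \eqref{pb}, $\zeta\Delta_\Sigma q=\dv(\zeta\nabla'q)+O(\ell^{-2})$. The field $\zeta\nabla'q$ is Lipschitz and tangent to $\G_s$. So \eqref{gauss} gives
\[
I_1=\int\zeta\,\nabla'(q_0-q)\cdot\nabla'\Psi(m)+O(\ell^{-2}L).
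\]
By \eqref{pb},
\[
|\nabla'(q_0-q)|\le C\min\{\ell^{-2},\ell^{-3}|r|\}\le C\ell^{-5/2}|r|^{1/2}.
\]
The second bound in \eqref{c3} now yields $|I_1|\le C\ell^{-5/2}N$.

\smallskip\noindent\emph{Estimate of $I_2$.}
By \eqref{frozen}, \eqref{pb} and \eqref{c4}, replacing $dx$ by $dr\,dS$ costs at most $C\ell^{-2}N$. Let $k_0$ be a function with $k_0'=k/\psi'$ on $(-1,1)$ and $k_0'=0$ elsewhere. It is Lipschitz, because $|k|\le C\sqrt W$. Write
\[
k(m)=\e\,\partial_rk_0(m)+k_1 .
\]
Where $|m|<1$ we have $k_1=k_0'(m)(\psi'(m)-\e\partial_\nu m)$, and elsewhere $k_1=k(m)$. Hence, by \eqref{c1} and \eqref{c2},
\[
\|k_1\|_{L^2(U_s)}+\e\|\nabla_yk_0(m)\|_{L^2(U_s)}\le C\sqrt{\e\EE}\le CN .
\]
We integrate by parts once in $r$ and once in $y$. No term appears at $r=0$, since $\Delta_\Sigma q$ is continuous there. We obtain
\[
\iint\zeta(\Delta_\Sigma q)k(m)\,dr\,dS=\iint\Big(\zeta(\Delta_\Sigma q)k_1+\e\,\nabla_y\partial_r(\zeta q)\cdot\nabla_yk_0(m)\Big)dr\,dS .
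\]
Both $\zeta\Delta_\Sigma q$ and $\nabla_y\partial_r(\zeta q)$ are bounded by $C(\ell+|r|)^{-3}$, whose $L^2$ norm is at most $C\ell^{-5/2}$. Thus $|I_2|\le C\ell^{-5/2}N$.
\end{proof}

\subsection{Choice of the terminal datum}
In this subsection all quantities are evaluated at $s=t$, where $\ell=\e^{1/2}$.

\begin{lem}\label{term}
Let $N\le1$ and $0<\rho<\rho_0/2$. The function $\varphi$ can be chosen so that
\[
L\le\int\Phi R+C\Theta,\qquad\Theta=\rho^{1/4}N+\e+\sqrt{\e N}+(N/\rho)^{\frac n{n-1}},
\]
with $C$ independent of $\rho$.
\end{lem}

\begin{proof}
Note that $|Z|\le C\sqrt{W(m)}$ where $\chi m\ge-1/2$, and $|Z|\ge c$ elsewhere. Also $\int\sqrt{W(m)}\le C\Theta$ by \eqref{c4}.

\smallskip\noindent\emph{Step 1: the region $|d|>\rho$.}
The function $\omega Z$ belongs to $H^1$, and $|\nabla(\omega Z)|\le C\omega\,e(m)+C|Z|$. By \eqref{c1} and the Sobolev inequality, $\|\omega Z\|_{n/(n-1)}\le CN$. So the set $\{|d|>\rho,\ \chi m<-1/2\}$ has measure at most $C(N/\rho)^{n/(n-1)}$. Therefore
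\begin{equation}\label{out}
\int_{\{|d|>\rho\}}|Z|\le C\Theta .
\end{equation}

\smallskip\noindent\emph{Step 2: reduction to a height function.}
For $y\in\Sigma$, let $h(y)=\int_{-\rho}^\rho Z\,dr$, and let $h_\pm(y)$ be the integral of $|Z|$ over $0<\pm r<\rho$. Since $Z$ has the sign of $-r$,
\[
\int_{-\rho}^\rho|Z|\,dr=|h|+2\min\{h_+,h_-\}.
\]
For a.e.\ $y$, the function $r\mapsto m(y,r)$ is absolutely continuous. Suppose that $m(y,0)\ge0$. If $m\ge-1/2$ on $(0,\rho)$, then $h_+\le C\int_0^\rho\sqrt{W(m)}\,dr$. If not, then
\[
\int_0^\rho(\partial_r\Psi(m))_-\,dr\ge\Psi(0)-\Psi(-1/2)>0,
\]
while $h_+\le2\rho$. When $m(y,0)<0$, the same argument applies to $h_-$. In all cases,
\[
\min\{h_+,h_-\}\le C\int_{-\rho}^\rho\Big(\sqrt{W(m)}+\rho\,(\partial_r\Psi(m))_-\Big)dr .
\]
We integrate over $\Sigma$ and use \eqref{c2}, \eqref{out} and $|J-1|\le C\rho$. This gives
\[
L\le\int_\Sigma|h|\,dS+C\Theta .
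\]

\smallskip\noindent\emph{Step 3: duality.}
Take $\varphi=\sgn h$. By Lemma \ref{mult}, $\varphi-p=\dv_\Sigma Q$ with $|Q|\le C(\e^{1/2}+|r|^{3/4})$. Below, double integrals are over $\Sigma\times(-\rho,\rho)$ with respect to $dr\,dS$. Since $\chi$ does not depend on $y$,
\[
\int_\Sigma|h|\,dS=\iint\varphi Z=\iint pZ-\iint Q\cdot\nabla_y\Psi(m).
\]
By \eqref{c3}, the last integral is bounded by $C\sqrt{\e\EE}+C\rho^{1/4}\EE\le C\Theta$. For $|r|<\rho$ we have $|p-J\Phi|\le C\rho^{1/2}$ by \eqref{t1}. Using also $|\Phi|\le C$ and \eqref{out}, we find $\iint pZ\le\int\Phi Z+C\Theta$. Finally, $|\int\Phi(Z-R)|\le C\int\sqrt{W(m)}\le C\Theta$.
\end{proof}

\subsection{Proof of Theorem \ref{l1}}
Choose $\rho$ small, depending on $\kappa$, in Lemma \ref{term}. By Young's inequality,
\[
L(t)\le\int\Phi(t)R(t)+\kappa N(t)+C_\kappa\big(\e+N(t)^{\frac n{n-1}}\big).
\]
Now integrate \eqref{ev} over $(0,t)$. We have $|\int\Phi(0)R(0)|\le C\eta$ and $\ell\ge(t-s)^{1/3}$. Since $(t-s)^{-1/3}$ is square integrable, the term containing $G$ contributes at most $C\delta_\e$. Moreover,
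\[
C(t-s)^{-1/3}N^{1/2}\|\nabla w\|_2\le\kappa\|\nabla w\|_2^2+C_\kappa(t-s)^{-2/3}N .
\]
Hence
\[
\int\Phi(t)R(t)\le\kappa D(t)+C\eta+C_\kappa\int_0^t(t-s)^{-5/6}N(s)\,ds .\qquad\qed
\]

\section{Proofs of Theorems \ref{main} and \ref{sharp}}\label{s5}

\subsection{Proof of Theorem \ref{main}}
Fix $\kappa=1/(4C_1)$, and then $N_1\in(0,N_0]$ with $C_1C_\kappa N_1^{1/(n-1)}\le1/4$. If $\eta_0$ is small, then $N(0)<N_1$ by \eqref{init}. Let $t_*\le T$ be the largest time such that $N\le N_1$ on $[0,t_*]$.

Insert Theorem \ref{l1} into Theorem \ref{energy}. The terms $\kappa(N+D)$ and $N^{n/(n-1)}$ are absorbed by the left side, and we get
\begin{equation}\label{gron}
N(t)+D(t)\le C\eta+C\int_0^t(t-s)^{-5/6}N(s)\,ds\qquad\text{for }t\le t_* .
\end{equation}
For $\lambda>0$, the number $N_*=\max_{t\le t_*}e^{-\lambda t}N(t)$ therefore satisfies $N_*\le C\eta+C\lambda^{-1/6}N_*$. Fixing $\lambda$ large and returning to \eqref{gron}, we find $N+D\le C_2\eta$ on $[0,t_*]$, with $C_2$ independent of $t_*$. If $C_2\eta_0<N_1$, the continuity of $N$ forces $t_*=T$.

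Now \eqref{est1} follows from \eqref{c4}, \eqref{gap} and \eqref{c1}. Estimate \eqref{est2} follows from \eqref{gt2}, since $\mu^\e-\mu=w-(G_2^\e-G_2)$. \qed

\medskip
The first part of Corollary \ref{cor} is the case $\delta_\e\to0$. For the second part, take the data \eqref{glued} and $G_i^\e=G_i$. Any two classical solutions with the same initial phases are then limits of the same family $m^\e$.

\subsection{Proof of Theorem \ref{sharp}}
(a) For small $\e$, Theorem \ref{main} gives $\|\nabla m^\e\|_2\le C\e^{-1/2}$ and $\|R\|_1\le C_M\e$ at all times. Let $\phi\in C_c^\infty(-1,1)$ with $0\le\phi\le1$ and $\phi(0)=1$. Put $\phi_\e=\phi(d/(\kappa\e))$, where $\kappa\in(0,1)$. For smooth $b$, \eqref{gauss} and the Cauchy--Schwarz inequality give
\begin{equation}\label{low}
\int R\dv(b\phi_\e\nu)=2\int_{\G_t}b-\int b\phi_\e\,\partial_\nu m^\e\ge2\int_{\G_t}b-C\|b\|_\infty\kappa^{1/2}.
\end{equation}
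Take $b=1$ and $\kappa$ small. Since $|\dv(\phi_\e\nu)|\le C/(\kappa\e)$, we get $\|R\|_1\ge c\e$.

If $V\not\equiv0$, choose $0\le\vartheta\in C_c^\infty(0,T)$ with $\int_0^T\vartheta\int_{\G_t}V^2>0$. Test \eqref{diff} with $\Phi=\vartheta V\phi_\e$. We have $\partial_t\Phi=-\dv(\vartheta V^2\phi_\e\nu)+O(1)$. So \eqref{low} with $b=\vartheta V^2$ gives, for $\kappa$ and $\e$ small,
\[
\int_0^T\Big(\langle G,\Phi\rangle-\int\nabla w\cdot\nabla\Phi\Big)dt=-\int_0^T\!\!\int R\,\partial_t\Phi\ge c .
\]
As $\|\Phi\|_{L^2(0,T;H^1)}\le C_\kappa\e^{-1/2}$, it follows that $D(T)^{1/2}+\delta_\e\ge c\e^{1/2}$. Since $\delta_\e\le M\e$, this is the second claim.

\smallskip
(b) We hide a thin layer of the negative phase along $\partial\Om$. Such layers are excluded by hypothesis in the radial result \cite[Theorem 1.3]{Le10}.

Consider $\Om_t^+=\{a(t)<|x|<b(t)\}$ with $0<a<b<1$, and put $\sigma_n=\sigma(n-1)/2$. The potential in \eqref{ms} equals $-\sigma_n/a$ for $|x|\le a$ and $\sigma_n/b$ for $|x|\ge b$. In between, its radial derivative is $F|x|^{1-n}$, where
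\[
F=F(a,b)=\sigma_n\Big(\frac1a+\frac1b\Big)\Big(\int_a^br^{1-n}dr\Big)^{-1}>0 .
\]
Thus \eqref{ms} reduces to
\[
a'=-\tfrac12Fa^{1-n},\qquad b'=-\tfrac12Fb^{1-n}.
\]
This system is smooth on $\{0<a<b\}$, including $b=1$. Hence there are $T,c>0$ such that, for $a(0)=1/2$ and every $b(0)\in[3/4,1)$, the solution exists on $[0,T]$ and satisfies $a(t)\le1/2-ct$ and $b(t)\le b(0)$.

Let $\chi_j$ be the classical solution with $b(0)=1-1/j$, $j\ge4$. Then $\chi_j(0)\to\chi$ in $L^1$, while $\|\chi_j(t)-\chi\|_1\ge ct$. Apply Theorem \ref{main} to $\chi_j$, with the corresponding data \eqref{glued}. We can choose $\e_j\le1/j$ so small that the left side of \eqref{est1}, formed with $\chi_j$, is at most $1/j$ on $[0,T]$. These solutions have the required properties, and their initial energies tend to $\sigma|\G_0|+\sigma|\partial\Om|$. \qed

\section{Appendix}

\subsection*{A.1: Functions of the Laplace--Beltrami operator}
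Let $\Sigma=\G_t$ and $A=\sqrt{-\Delta_\Sigma}$. The surfaces $\G_t$ form a smooth compact family, so all constants below are uniform in $t$.

\begin{lem}\label{mult}
Let $|\varphi|\le1$, $0<\ell\le C$, $0\le r\le C$, and $p=\exp(-rA-\frac\sigma2\ell^3A^3)\varphi$. Then, for all integers $j,k\ge0$,
\[
\|\nabla^jA^kp\|_\infty\le C_{j,k}(\ell+r)^{-j-k}.
\]
Moreover, $\varphi-p=\dv_\Sigma Q$ for a vector field $Q$ with $\|Q\|_\infty\le C(\ell+r^{3/4})$.
\end{lem}

\begin{proof}
We may work on one component of $\Sigma$. We first recall the standard bound
\begin{equation}\label{block}
\|\nabla^jb(hA)\varphi\|_\infty\le C_jh^{-j}\|b\|_{C^{n+1}}\qquad(0<h\le C),
\end{equation}
for even smooth $b$ supported in $[-2,2]$. The argument is that of \cite{CGT}.

Write $b(\lambda)=e^{-\lambda^2}b_1(\lambda)$. Then $\nabla^jb(hA)\varphi(y)=\int_\Sigma\varphi\,b_1(hA)\mathsf k\,dS$, where $\mathsf k$ is the $j$-th derivative in $y$ of the heat kernel at time $h^2$. The short time expansion of the heat kernel \cite[Chapter 2]{BGV} gives
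\[
|\mathsf k(z)|\le C_jh^{1-n-j}\big(1+\dist(y,z)/h\big)^{-n-1}.
\]
Split $\mathsf k$ into pieces supported in the shells $ih\le\dist(y,\cdot)<(i+1)h$. The operator $\cos(\theta hA)$ is a contraction on $L^2$ and enlarges supports by at most $|\theta|h$. Applying the Cauchy--Schwarz inequality to each piece and summing, we get
\[
\|\cos(\theta hA)\mathsf k\|_1\le C_jh^{-j}(1+|\theta|)^{(n-1)/2}.
\]
Since $b_1(hA)=\frac1{2\pi}\int\hat b_1(\theta)\cos(\theta hA)\,d\theta$, this proves \eqref{block}.

The nonzero spectrum of $A$ is bounded below. Let $a$ be smooth on $(0,\infty)$, with $a(0)=0$. A dyadic partition of unity and \eqref{block} give
\begin{equation}\label{dyadic}
\|\nabla^ja(A)\varphi\|_\infty\le C_j\sum_{\Lambda\in2^{\mathbb Z},\,\Lambda\ge c}\Lambda^j\max_{i\le n+1}\ \sup_{\Lambda/2\le\lambda\le2\Lambda}|(\lambda\partial_\lambda)^ia(\lambda)| .
\end{equation}
For $j\ge1$ the value $a(0)$ is irrelevant. Put $z=r\lambda+\frac\sigma2\ell^3\lambda^3$ and $\beta=\ell+r$. For $0\le i\le n+1$,
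\[
|(\lambda\partial_\lambda)^ie^{-z}|\le Ce^{-\beta\lambda/2},\qquad|(\lambda\partial_\lambda)^i(1-e^{-z})|\le C\min\{z,1\}\le C\beta\lambda .
\]
If $j+k\ge1$, the first claim follows from \eqref{dyadic} with $a=\lambda^ke^{-z}$. If $j=k=0$, take $a=e^{-z}-e^{-\beta^2\lambda^2}$. The terms of the sum are then at most $C\min\{\beta\Lambda,(\beta\Lambda)^{-1}\}$, and $e^{\beta^2\Delta_\Sigma}$ is a contraction on $L^\infty$.

Finally, let $Q=\nabla a(A)\varphi$ with $a=-\lambda^{-2}(1-e^{-z})$ for $\lambda>0$. Then $\dv_\Sigma Q=\varphi-p$, and
\[
\|Q\|_\infty\le C\sum_{\Lambda\ge c}\Lambda^{-1}\Big((r\Lambda)^{3/4}+\min\{(\ell\Lambda)^3,1\}\Big)\le C(r^{3/4}+\ell).\qedhere
\]
\end{proof}

\subsection*{A.2: A barrier at the interface}

\begin{lem}\label{barrier}
Let $u$ be smooth up to the boundary in each of $\Om_s^\pm$, with $\dn u=0$ on $\partial\Om$. Suppose that $|\Delta u|\le M\omega^{-3/2}$ in $\Om\setminus\G_s$, and that both traces of $u$ on $\G_s$ are bounded by $M'$. Then $|u|\le M'+CM\omega^{1/2}$.
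\end{lem}

\begin{proof}
Away from $\G_s$, the function $b_0=\zeta|d|^{1/2}$ satisfies
\[
-\Delta b_0=\tfrac14\zeta|d|^{-3/2}+O(|d|^{-1/2})\ge c\,\omega^{-3/2}-C .
\]
Let $b_1$ solve $-\Delta b_1=1$ in $\Om\setminus\G_s$, with $b_1=0$ on $\G_s$ and $\dn b_1=0$ on $\partial\Om$. Then $0\le b_1\le C\omega$. A positive linear combination $b$ of $b_0$ and $b_1$ therefore satisfies
\[
-\Delta b\ge\omega^{-3/2},\qquad 0\le b\le C\omega^{1/2},\qquad\dn b=0 .
\]
Apply the maximum principle and Hopf's lemma to $\pm u-M'-Mb$ in each component of $\Om\setminus\G_s$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} {\sc N.~D. Alikakos, P.~W. Bates and X. Chen}, {\em Convergence of the Cahn--Hilliard equation to the Hele--Shaw model}, Arch. Rational Mech. Anal., 128 (1994), pp.~165--205.

\bibitem{AF} {\sc N.~D. Alikakos and G. Fusco}, {\em The spectrum of the Cahn--Hilliard operator for generic interface in higher space dimensions}, Indiana Univ. Math. J., 42 (1993), pp.~637--674.

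\bibitem{ABK} {\sc D.~C. Antonopoulou, D. Bl\"omker and G.~D. Karali}, {\em The sharp interface limit for the stochastic Cahn--Hilliard equation}, arXiv:1507.07469.

\bibitem{AKK} {\sc D.~C. Antonopoulou, G.~D. Karali and G.~T. Kossioris}, {\em Asymptotics for a generalized Cahn--Hilliard equation with forcing terms}, Discrete Contin. Dyn. Syst., 30 (2011), pp.~1037--1054.

\bibitem{AKO} {\sc D.~C. Antonopoulou, G.~D. Karali and E. Orlandi}, {\em A Hilbert expansions method for the rigorous sharp interface limit of the generalized Cahn--Hilliard equation}, arXiv:1301.0909.

\bibitem{BM} {\sc \v{L}. Ba\v{n}as and J.~D. Mukam}, {\em Improved estimates for the sharp interface limit of the stochastic Cahn--Hilliard equation with space-time white noise}, arXiv:2304.14785.

\bibitem{BGV} {\sc N. Berline, E. Getzler and M. Vergne}, Heat Kernels and Dirac Operators, Springer, 1992.

\bibitem{CCO} {\sc E.~A. Carlen, M.~C. Carvalho and E. Orlandi}, {\em Approximate solutions of the Cahn--Hilliard equation via corrections to the Mullins--Sekerka motion}, Arch. Ration. Mech. Anal., 178 (2005), pp.~1--55.

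\bibitem{CGT} {\sc J. Cheeger, M. Gromov and M. Taylor}, {\em Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom., 17 (1982), pp.~15--53.

\bibitem{Chen94} {\sc X. Chen}, {\em Spectrum for the Allen--Cahn, Cahn--Hilliard, and phase-field equations for generic interfaces}, Comm. Partial Differential Equations, 19 (1994), pp.~1371--1395.

\bibitem{Chen96} {\sc X. Chen}, {\em Global asymptotic limit of solutions of the Cahn--Hilliard equation}, J. Differential Geom., 44 (1996), pp.~262--311.

\bibitem{CHY} {\sc X. Chen, J. Hong and F. Yi}, {\em Existence, uniqueness, and regularity of classical solutions of the Mullins--Sekerka problem}, Comm. Partial Differential Equations, 21 (1996), pp.~1705--1727.

\bibitem{EZ} {\sc C.~M. Elliott and S. Zheng}, {\em On the Cahn--Hilliard equation}, Arch. Rational Mech. Anal., 96 (1986), pp.~339--357.

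\bibitem{ES} {\sc J. Escher and G. Simonett}, {\em Classical solutions for Hele--Shaw models with surface tension}, Adv. Differential Equations, 2 (1997), pp.~619--642.

\bibitem{FHLS} {\sc J. Fischer, S. Hensel, T. Laux and T.~M. Simon}, {\em A weak-strong uniqueness principle for the Mullins--Sekerka equation}, arXiv:2404.02682.

\bibitem{FLS} {\sc J. Fischer, T. Laux and T.~M. Simon}, {\em Convergence rates of the Allen--Cahn equation to mean curvature flow: a short proof based on relative entropies}, SIAM J. Math. Anal., 52 (2020), pp.~6222--6233.

\bibitem{GT} {\sc D. Gilbarg and N.~S. Trudinger}, Elliptic Partial Differential Equations of Second Order, 2nd ed., Springer, 1983.

\bibitem{HS} {\sc S. Hensel and K. Stinson}, {\em Weak solutions of Mullins--Sekerka flow as a Hilbert space gradient flow}, Arch. Ration. Mech. Anal., 248 (2024), article 8.

\bibitem{Le08} {\sc N.~Q. Le}, {\em A Gamma-convergence approach to the Cahn--Hilliard equation}, Calc. Var. Partial Differential Equations, 32 (2008), pp.~499--522.

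\bibitem{Le10} {\sc N.~Q. Le}, {\em On the convergence of the Ohta--Kawasaki equation to motion by nonlocal Mullins--Sekerka law}, arXiv:0912.0219.

\bibitem{LM} {\sc S. Luckhaus and L. Modica}, {\em The Gibbs--Thompson relation within the gradient theory of phase transitions}, Arch. Rational Mech. Anal., 107 (1989), pp.~71--83.

\bibitem{OScW} {\sc F. Otto, S. Scholtes and M.~G. Westdickenberg}, {\em Optimal $L^1$-type relaxation rates for the Cahn--Hilliard equation on the line}, SIAM J. Math. Anal., 51 (2019), pp.~4645--4682.

\bibitem{OSW} {\sc F. Otto, R. Schubert and M.~G. Westdickenberg}, {\em Convergence to the planar interface for a nonlocal free-boundary evolution}, arXiv:2309.14215.

\bibitem{Pego} {\sc R.~L. Pego}, {\em Front migration in the nonlinear Cahn--Hilliard equation}, Proc. Roy. Soc. London Ser. A, 422 (1989), pp.~261--278.

\bibitem{Stoth} {\sc B. Stoth}, {\em Convergence of the Cahn--Hilliard equation to the Mullins--Sekerka problem in spherical symmetry}, J. Differential Equations, 125 (1996), pp.~154--183.

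\end{thebibliography}
\end{document}
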